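# Cubic expanders and a single Kazhdan cover for all symmetric groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a quotient of $\mathrm{PSL}_2(\mathbb Z)$ that has Kazhdan's property (T) and maps onto $\mathrm{Alt}(n)$ and $\mathrm{Sym}(n)$ for every $n\ge 9$. Hence these groups have 3-regular expander Cayley graphs on two generators. We also show that, for $n\ge625$, every $d$-generated direct power of $\mathrm{Alt}(n)$ has $O(d)$ generators with an absolute spectral gap.

## 1. Introduction

Kassabov [Ka] proved that $\mathrm{Alt}(n)$ and $\mathrm{Sym}(n)$ have generating sets of bounded size whose Cayley graphs are expanders. The proof in the arXiv version uses up to $10^9$ generators, and he remarks that 20 involutions suffice for large $n$. The strongest later results that I know are the following.

* **All $n$.** Ershov, Jaikin-Zapirain and Kassabov [EJK] found a group with the weaker property $(\tau)$ that maps onto all alternating groups. They also found a group with property (T) that maps onto all finite simple groups of Lie type of rank at least 2.
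* **Sparse sets of $n$.** For $k\ge4$, the group $\mathrm{Aut}(F_k)$ has property (T) [KNO, KKN, Ni] and infinitely many alternating quotients [Gi]. Caprace and Kassabov [CK] gave further such groups. They also gave 4-regular expander Cayley graphs of $\mathrm{Alt}(n)$ for special degrees, such as $n=p^7-1$.
* **Direct powers.** For each $c$, Bartholdi and Kassabov [BK] found a Kazhdan group mapping onto $\mathrm{Alt}(n)^t$ with $\log t\approx(\log n)^c$, for infinitely many $n$. For $S$ simple, nonabelian, and not alternating or Suzuki, Lubotzky and Shomroni [LS] showed that a $d$-generated power of $S$ has $O(d)$ generators with gap $\Omega(d^{-\log_23})$. They conjecture an absolute gap for all nonabelian finite simple groups. Salehi Golsefidy and Li [SGL] obtained a gap independent of $d$ for each fixed $\mathrm{SL}_r(\mathbb F_p)$ with $r\ge3$, $p\ge5$.

It is recorded in [LS] as unknown whether two generators suffice to make the finite simple groups expanders. Our main theorem settles the alternating case in a strong form.

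**Theorem A.** *There is a group $\Gamma=\langle a,b\rangle$ with $a^2=b^3=1$ that has property (T) and maps onto $\mathrm{Alt}(n)$ and onto $\mathrm{Sym}(n)$ for every $n\ge9$.*

**Corollary B.** *There is $\epsilon>0$ such that, for every $n\ge9$, each of $\mathrm{Alt}(n)$ and $\mathrm{Sym}(n)$ has generators of orders 2 and 3 whose 3-regular Cayley graph is an $\epsilon$-expander.*

The number of generators and the degree are optimal. So is the range of $n$, since $\mathrm{Alt}(8)$ is not generated by elements of orders 2 and 3 [Mi]. The generators are explicit, but the resulting $\epsilon$ is extremely small. Combined with [EJK], Theorem A gives one Kazhdan group that maps onto all nonabelian finite simple groups other than those of Lie type of rank one.

The *gap* of a symmetric multiset in a finite group is one minus the second largest eigenvalue of its averaging operator.

**Theorem C.** *There is an absolute constant $C$ such that, for $n\ge625$, $d\ge1$ and $1\le t\le(n!)^d$, the group $\mathrm{Alt}(n)^t$ has a symmetric generating multiset of size at most $Cd$ and gap at least $1/C$.*

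A $d$-generated power satisfies $t\le(n!)^d$. So Theorem C is optimal up to the value of $C$, and it proves the conjecture of [LS] for $\mathrm{Alt}(n)$ with $n\ge625$. It asserts expansion only, not a Kazhdan cover.

**Method.** We build transitive polynomial actions whose size can be prescribed exactly (§3). We enlarge the acting group to a full group (§4), show that this group has property (T) (§5), and then generate it, up to index two, by two elements (§6). Theorem C is proved in §7.

The angle method is due to Dymara–Januszkiewicz [DJ] and Ershov–Jaikin-Zapirain [EJ]. Its use with polynomial transvections follows [CK, BK]. The group in §4 is modelled on Nekrashevych's alternating full groups [Ne], and §6 joins coset diagrams in the manner of Higman and Conder [Co]. Standard facts about property (T) are in [BHV].

## 2. Angles between subgroups

In a unitary representation $V$, let $P_H$ be the projection onto the $H$-fixed vectors $V^H$. Recall that $\operatorname{dist}(\xi,V^H)\le\sup_{h\in H}\|h\xi-\xi\|$. Put
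$$\varepsilon(H,K)=\sup_V\|P_HP_K-P_{\langle H,K\rangle}\|.$$
This is the supremum of $|\langle\xi,\eta\rangle|$ over unit vectors $\xi\in V^H$, $\eta\in V^K$, in representations of $\langle H,K\rangle$ without invariant vectors. For a finite group it suffices to consider irreducible $V$.

**Lemma 2.1** ([DJ, EJ]). *Let $G=\langle K_1,\dots,K_k\rangle$, with $\varepsilon(K_i,K_j)\le\varepsilon<1/(k-1)$ for $i\neq j$. Then*
$$\sum_i(1-P_{K_i})\ge(1-(k-1)\varepsilon)(1-P_G).$$
*In particular, $G$ has property (T) if the $K_i$ are finite.*

*Proof.* Put $Q_i=1-P_{K_i}$. The operator $Q_i+Q_j$ is at least $1-\varepsilon$ on the orthogonal complement of its kernel. Hence $(Q_i+Q_j)^2\ge(1-\varepsilon)(Q_i+Q_j)$, that is, $Q_iQ_j+Q_jQ_i\ge-\varepsilon(Q_i+Q_j)$. So $\Delta=\sum Q_i$ satisfies $\Delta^2\ge(1-(k-1)\varepsilon)\Delta$, and its kernel is $V^G$. ∎

Bounds of the next kind appear in [EJ, CK].

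**Lemma 2.2.** *Suppose $\langle H,K\rangle$ is a finite $p$-group. Then $\varepsilon(H,K)\le p^{-1/2}$ if its class is at most 2, and $\varepsilon(H,K)\le2p^{-1/16}$ if its class is at most 5.*

*Proof.* Let $\varepsilon_c$ be the best bound for class at most $c$. Nontrivial one-dimensional representations contribute nothing, so $\varepsilon_1=0$. Any other nontrivial irreducible $V$ has dimension at least $p$. The action on $\operatorname{End}V$ factors through the quotient by the centre, and its invariants are the scalars. For unit vectors $\xi\in V^H$ and $\eta\in V^K$ we get
$$|\langle\xi,\eta\rangle|^2=\langle\xi\xi^*,\eta\eta^*\rangle\le 1/\dim V+\varepsilon_{c-1}.$$
Thus $\varepsilon_c^2\le1/p+\varepsilon_{c-1}$. This gives $\varepsilon_2\le p^{-1/2}$ and, by induction, $\varepsilon_c\le2p^{-1/2^{c-1}}$. ∎

Let $\mathcal P,\mathcal Q$ be partitions of a finite probability space. Their *maximal correlation* $\rho$ is the largest correlation between a $\mathcal P$-measurable function $f$ and a $\mathcal Q$-measurable function $g$. Equivalently,
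$$1-\rho=\inf_{f,g}\frac{\operatorname{Var}(f-g)}{\operatorname{Var}f+\operatorname{Var}g}.$$
Multiplying the measure by a density that is uniformly $1+o(1)$ multiplies every variance by $1+o(1)$, and so changes $\rho$ by $o(1)$. Passing to a Cartesian power does not change $\rho$, since singular values multiply under tensor products.

**Lemma 2.3.** *Let $\mathcal P,\mathcal Q$ be partitions of a finite set $O$ with maximal correlation at most $1/10$ for the uniform measure. There is $M_0$ with the following property. If all fibres of $\pi:\Omega\to O$ have size $M$ or $M+1$, with $M\ge M_0$, then*
$$\varepsilon\Big(\prod_{P\in\mathcal P}\mathrm{Alt}(\pi^{-1}P),\ \prod_{Q\in\mathcal Q}\mathrm{Alt}(\pi^{-1}Q)\Big)\le\frac15 .$$

*Proof.* Only constants are measurable for both partitions; we refer to this as connectivity. It implies that the two groups generate $\mathrm{Alt}(\Omega)$.

*Reduction to symmetric groups.* Let $S_{\mathcal P},S_{\mathcal Q}$ be the corresponding products of symmetric groups. A representation of $\mathrm{Alt}(\Omega)$ without invariant vectors embeds, by induction, in a representation of $\mathrm{Sym}(\Omega)$ containing neither the trivial nor the sign character. There the two fixed spaces split under $S_{\mathcal P}$ and $S_{\mathcal Q}$ according to a choice of sign for each part. By connectivity and by considering transpositions within fibres, a summand of the first is orthogonal to a summand of the second unless all their signs are equal. The all-minus case becomes the all-plus case on twisting by the sign character. So it suffices to bound $\varepsilon(S_{\mathcal P},S_{\mathcal Q})$.

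Put $N=|\Omega|$ and $\mu(y)=|\pi^{-1}y|/N$. List $\Omega$ in a uniformly random order and apply $\pi$. This gives a uniformly random word $x$ in the set $\mathcal S\subset O^N$ of words with empirical distribution $\mu$. Call its law $\nu$. Computing in the regular representation, $\varepsilon(S_{\mathcal P},S_{\mathcal Q})$ is the maximal correlation between the sequence of $\mathcal P$-parts of $x$ and its sequence of $\mathcal Q$-parts.

The conditional expectations commute with $\mathrm{Sym}(N)$, which permutes coordinates. We may therefore assume that $f,g$ are unit vectors of mean zero in $L^2(\nu)$, both isotypic of one irreducible type $\tau$. Let $d=\lceil\log^2N\rceil$ and let $N\to\infty$.

*Case 1: $\tau$ has a nonzero $\mathrm{Sym}(N-d)$-fixed vector.* An equivariant operator between $\tau$-isotypic spaces attains its norm on $\mathrm{Sym}(N-d)$-fixed vectors. As the empirical distribution is fixed, we may thus assume that $f,g$ depend only on $x_1,\dots,x_d$. The law of these coordinates has density $(1+O(d/N))^d=1+o(1)$ with respect to the uniform measure on $O^d$. So the correlation is at most $1/10+o(1)$.

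*Case 2: it has none.* For $\theta\in(\mathbb R/2\pi\mathbb Z)^O$ define the contraction
$$T_\theta:L^2(\mathcal Q,\mu)\to L^2(\mathcal P,\mu),\qquad T_\theta u=\mathbb E_\mu[e^{i\theta}u\mid\mathcal P].$$
If $\|T_\theta u\|=\|u\|$, then $e^{i\theta}u$ is $\mathcal P$-measurable. By connectivity such $u$ form a space of dimension at most one. By compactness, the second singular value of $T_\theta$ is at most some $\sigma<1$, uniformly in $\theta$ and in $\mu$ near the uniform measure.

Extend $f,g$ by zero to $\mathcal P^N,\mathcal Q^N$. Their norms for the product measure $\mu^N$ are at most 1. Fix a top singular vector of $T_\theta$, and consider the tensors that have it in at least $N-d$ positions. They span a representation generated by $\mathrm{Sym}(N-d)$-fixed vectors, so they are orthogonal to $g$. Hence $\|T_\theta^{\otimes N}g\|\le\sigma^d$.

Now $1_{\mathcal S}(x)$ is the average over $\theta$ of $e^{-iN\langle\theta,\mu\rangle}\prod_ke^{i\theta(x_k)}$. Also $\mu^N(\mathcal S)\ge(N+1)^{-|O|}$, because $\mu$ is the most likely empirical distribution. Therefore
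$$|\mathbb E_\nu[\bar fg]|\le\mu^N(\mathcal S)^{-1}\sup_\theta|\langle T_\theta^{\otimes N}g,f\rangle|\le(N+1)^{|O|}\sigma^d=o(1).\qquad∎$$

## 3. Polynomial actions of prescribed size

Fix a prime $p>20^{16}$. Put $Q=p^4$ and $\delta=Q^{-Q-1}$. For integers $\ell>Q$ and $0\le z\le\delta Q^\ell$, we construct an action on exactly $Q^\ell-z$ points.

Let $R=\mathbb F_p[t]/(t^\ell)$, and write $v[i]$ for the coefficient of $t^i$ in $v\in R$. A point of $R^4$ has four *registers* $v,w_0,w_1,w_2$. We put $w=(w_0,w_1,w_2)$ and read these indices modulo 3. The notation $x\mathrel{+}=f$ means the map that adds $f$ to the register $x$ and fixes the others.

Write $z=\sum_{j=Q+1}^{\ell}d_jQ^{\ell-j}$ with $0\le d_j<Q$. For each $j$ and each $0\le s<d_j$, *mark* the binary word $(c_0,\dots,c_{j-1})$ whose ones are in positions $s$ and $j-1$. No marked word is a prefix of another. For a marked word $c$ of length $j$, put
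$$Z_c=\{(v,w): (v[0],\dots,v[j-1])=c,\ w\equiv0 \bmod t^j\}.$$
These sets are disjoint, and $|Z_c|=Q^{\ell-j}$. So $Y_{\ell,z}=R^4\setminus\bigcup_cZ_c$ has $Q^\ell-z$ points.

Call a word *internal* if it is empty or a proper prefix of a marked word. For an internal word $c$ of length $i$, choose a polynomial $\chi_c(v[0],\dots,v[i-1])$ of degree at most 2 that is the indicator of $c$ among binary words with at most two ones. It exists because the squarefree monomials of degree at most 2 have a unitriangular evaluation matrix on these words. For $0\le i\le\ell$ put
$$h_i(v)=\sum_{\substack{c\text{ internal}\\|c|=i}}\chi_c(v)\prod_{\substack{\beta\in\{0,1\}\\ c\beta\text{ internal or marked}}}(v[i]-\beta).$$
Each $h_i$ has degree at most 4, and $h_\ell=0$.

**Lemma 3.1.** *Let $1\le j\le\ell$.*

1. *If $(v[0],\dots,v[j-1])$ is marked, then $h_0(v)=\dots=h_j(v)=0$.*
2. *If $h_0,\dots,h_j$ vanish on $v+t^jR$, then $v$ has a marked prefix of length at most $j$.*

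*Proof.* (1) For $i<j$, only the summand indexed by the length-$i$ prefix of $v$ can be nonzero, and its product has a zero factor. For $i=j$ all the $\chi_c(v)$ vanish, since a marked word is not internal.

(2) Suppose there is no such prefix. If the prefix of length $i<j$ is internal, then $h_i(v)=0$ forces the next prefix to be internal. So the prefix of length $j$ is internal, and $j<\ell$. On $v+t^jR$ the function $h_j$ is then a monic polynomial in $v[j]$ of degree at most $2<p$. It cannot vanish identically. ∎

Consider the nine maps
$$v\mathrel{+}=w_0,\qquad w_i\mathrel{+}=w_{i+1},\qquad w_i\mathrel{+}=t\,w_{i+1},\qquad w_1\mathrel{+}=h_0(v),\qquad w_1\mathrel{+}=\sum_{j=1}^{\ell}h_j(v)t^{j-1}.\tag{3.1}$$
By Lemma 3.1(1) they preserve every $Z_c$, so they permute $Y_{\ell,z}$.

**Lemma 3.2.** *The permutation group generated by (3.1) is transitive on $Y_{\ell,z}$. So is each of its normal subgroups with solvable quotient.*

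*Proof.* By the commutator relations for elementary matrices, the seven linear maps generate the perfect group $E=R^3\rtimes\mathrm{EL}_3(R)$. It contains all maps $v\mathrel{+}=rw_j$ and $w_i\mathrel{+}=rw_j$ with $r\in R$, $i\ne j$. Since $R$ is local, $E$ is transitive on $\{w\not\equiv0\bmod t\}$, which is more than half of $Y_{\ell,z}$.

In a given orbit, choose $(v,w)$ so that the ideal $t^jR$ generated by $w_0,w_1,w_2$ is as large as possible. Suppose $j\ge1$. The orbit contains $(v',w)$ for every $v'\in v+t^jR$. Apply the last two maps in (3.1). Maximality forces $h_0,\dots,h_j$ to vanish on $v+t^jR$. By Lemma 3.1(2), the point $(v,w)$ lies in some $Z_c$, a contradiction. So $j=0$, and the group is transitive.

A normal subgroup with solvable quotient contains $E$. Its orbits have equal size, and one of them contains more than half of the points. So it is transitive. ∎

Let the maps (3.1) act simultaneously on the disjoint union of all the $Y_{\ell,z}$. For each register $\alpha$, let $H_\alpha$ be generated by the maps that modify $\alpha$. It is a finite elementary abelian $p$-group.

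**Lemma 3.3.** *Let $H$ and $H'$ be generated by finitely many maps $x\mathrel{+}=f$ and $x'\mathrel{+}=f'$ respectively. Suppose that each $f$ is independent of $x$ and has degree at most 4 in the coordinates of $x'$, and that each $f'$ is independent of $x$ and $x'$. Then $\langle H,H'\rangle$ is a finite $p$-group of class at most 5.*

*Proof.* Let $M_e$ be the abelian group of all maps $x\mathrel{+}=f$ with $f$ independent of $x$ and of degree at most $e$ in $x'$. Then $H\le M_4$ and $[M_e,H']\le M_{e-1}$, where $M_{-1}=1$. As $H'$ is abelian, $M_4H'$ has class at most 5. A nilpotent group generated by finitely many elements of order $p$ is a finite $p$-group. ∎

No two registers in (3.1) depend on each other, so the lemma applies to every pair $H_\alpha,H_\beta$.

We also need these pair groups to act freely. Map $H_\alpha$ into $\prod_{\{\beta,\gamma\}}\langle H_\beta,H_\gamma\rangle$, by inclusion in the factors with $\alpha\in\{\beta,\gamma\}$ and trivially in the others. The images generate a nontrivial finite $p$-group $U$ of class at most 5. From now on $H_\alpha$ acts diagonally on the sets $U\times Y_{\ell,z}$, by left multiplication on $U$.

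Let $\Lambda$ be the group generated by the four $H_\alpha$ in this action, and put $H_{\alpha\beta}=\langle H_\alpha,H_\beta\rangle\le\Lambda$. Then:

* $H_{\alpha\beta}$ is a finite $p$-group of class at most 5, so $\varepsilon(H_\alpha,H_\beta)\le1/10$ by Lemma 2.2.
* $H_{\alpha\beta}$ acts freely on $U$, because the factor $\{\alpha,\beta\}$ records its action on all the $Y_{\ell,z}$.
* $\Lambda$ is transitive on each $U\times Y_{\ell,z}$, by Lemma 3.2 applied to the image of $\ker(\Lambda\to U)$.

All these groups are now fixed. In §§4–6, implied constants may depend on them.

## 4. A full group acting in every large degree

Let $W$ be a set of size $m$, a large constant that will be chosen in §6. Put
$$k_0=2/\delta,\qquad k_1=2Qk_0,\qquad L_k=mk|U|+1.$$
Let $T$ be least with $p^{T-1}\ge L_{k_1}$, so that $T=O(\log m)$.

**Lemma 4.1.** *Every sufficiently large $n$ can be written as*
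$$n=L_k|Y_{\ell,z}|+rp^{4\ell-T},\qquad k_0\le k\le k_1,\quad 0\le r<L_k,\quad \ell>\max(Q,T).$$

*Proof.* Choose $\ell$ with $L_{k_0}Q^\ell<n\le L_{k_0}Q^{\ell+1}$, and then $k$ with $L_{k-1}Q^\ell<n\le L_kQ^\ell$. Then $k_0<k\le k_1$. As $p\nmid L_k$, there is $0\le r<L_k$ such that $y=(n-rp^{4\ell-T})/L_k$ is an integer. Finally,
$$Q^\ell\ge y\ge(1-1/k-p^{-T})Q^\ell\ge(1-\delta)Q^\ell.\qquad∎$$

Fix such an expression for each large $n$. For $\nu=(n,e)$ with $e\in\{0,1\}$, let $Y_\nu$ be a copy of the corresponding $Y_{\ell,z}$. The bit $e$ will control parity. Put
$$Y=\bigsqcup_\nu Y_\nu,\qquad B=U\times Y.$$
The group $\Lambda$ acts on $B$, with orbits $B_\nu=U\times Y_\nu$. We regard $k,r,e$ as functions on $Y$ and on $B$.

### Definable sets

Let $F$ be the following set of $O(\log m)$ functions $Y\to\mathbb F_p$:
$$1,\qquad v[\ell-1],\qquad (vw_0)[\ell-1],\qquad w_0[j]\ \ (0\le j<T),\qquad\text{the base-$p$ digits of }k,r,e.$$
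Let $\mathcal A$ be the $\mathbb F_p$-algebra generated by their $\Lambda$-translates. Call a subset of $B$ *definable* if it is a finite union of sets $\{u\}\times D$ with $1_D\in\mathcal A$. The definable sets form the $\Lambda$-invariant Boolean algebra generated by the slices $\{u\}\times Y$ and the level sets of the functions in $F$.

Definable sets separate the points of each $B_\nu$. Indeed, on $Y_\nu$ the $E$-translates of $v[\ell-1]$ and $(vw_0)[\ell-1]$ span a space containing all coefficients of $w_0,w_1,w_2$ and $vw_1$. These single out the point $v=0$, $w=(0,1,0)$. Transitivity gives the same for every point.

### The set $X$

In $Y_\nu$ there are $p^{T-1}$ sets of the form $\{w_0\equiv c\bmod t^T\}$ with $c[0]=1$. Each has $p^{4\ell-T}$ points. Let $Y_*\subset Y$ consist, in each component, of the first $r$ of them in lexicographic order. Fix distinct $u_0,u_1\in U$, and put
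$$B_*=(\{u_0\}\times Y)\cup(\{u_1\}\times Y_*),\qquad \Sigma=\{(x,j):x\in B,\ 1\le j\le k(x)\},$$
$$X=(W\times\Sigma)\sqcup B_*.$$
We call the sets $\{\omega\}\times\Sigma$ *layers*. By Lemma 4.1, the part $X_\nu$ of $X$ over $B_\nu$ has exactly $n$ points.

View $X$ as a subset of $B\times J$, where $J=(W\times\{1,\dots,k_1\})\sqcup\{*\}$. The fibre over $x\in B$ has $mk(x)$ or $mk(x)+1$ points. A subset of $B\times J$ is *definable* if its slice at each index in $J$ is definable. In particular $X$ is definable.

A partial bijection of $X$ is *admissible* if it is a finite disjoint union of maps
$$(x,i)\mapsto(\lambda x,j)\qquad(x\in D),$$
with $D$ definable and $\lambda\in\Lambda$. The elements $\lambda$ are its *labels*. We use the same terms for $\Sigma\subset B\times\{1,\dots,k_1\}$. An *admissible 3-cycle* is an admissible permutation of order 3 that cyclically permutes three disjoint definable sets and fixes everything else.

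Let $G$ be the countable group generated by the admissible 3-cycles of $X$. Let $K_\alpha$ be the subgroup generated by those with labels in $H_\alpha$. Every admissible permutation normalizes $G$.

The group $G$ induces exactly $\mathrm{Alt}(X_\nu)$ on each $X_\nu$. Its generators are even there. Conversely, given three points of $X_\nu$, transitivity provides admissible maps from the first to the other two. By separation, we can restrict these maps so that the domain and the two images are disjoint and each meets $X_\nu$ in one point.

### Generating $G$

For $\sigma\in\mathrm{Sym}(W)$ and definable $D\subset\Sigma$, let $\sigma_D$ act by $\sigma$ on $W\times D$ and trivially elsewhere. We identify $\sigma$ with $\sigma_\Sigma$. For an admissible partial bijection $\phi$ of $\Sigma$ and distinct $\omega_1,\omega_2,\omega_3\in W$, let $c(\phi)$ be the admissible 3-cycle
$$(\omega_1,y)\mapsto(\omega_2,y)\mapsto(\omega_3,\phi y)\mapsto(\omega_1,y)\qquad(y\in\operatorname{dom}\phi).$$
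Different choices of the $\omega_i$ give conjugates under $\mathrm{Alt}(W)$.

Let $\Phi$ consist of the following partial bijections of $\Sigma$:

* $(x,j)\mapsto(x,1)$, for each $j\le k_1$;
* $(x,1)\mapsto(hx,1)$, for $h\in\bigcup_\alpha H_\alpha$;
* the identity of $D\times\{1\}$, where $D$ is a slice $\{u\}\times Y$ or a level set of a function in $F$.

Note that $|\Phi|=O(\log m)$.

**Lemma 4.2.** *Let $\Gamma'$ be a group of admissible permutations that contains $\mathrm{Alt}(W)$ and $c(\phi)$ for all $\phi\in\Phi$. Suppose that $\gamma^{-1}(B_*)$ lies in a single layer $\omega_*$ for some $\gamma\in\Gamma'$. Then $\Gamma'\ge G$. The same holds with $c(\phi^{-1})$ in place of $c(\phi)$.*

*Proof.* We use repeatedly that 3-cycles whose supports form a connected hypergraph generate the alternating group on the union of the supports.

Call $\phi$ *good* if $c(\phi)\in\Gamma'$. Call $D\subset\Sigma$ good if its identity map is good, that is, if $\mathrm{Alt}(W)_D\le\Gamma'$. Good sets are closed under complements. They are closed under intersections, because $[\sigma_D,\sigma'_{D'}]=[\sigma,\sigma']_{D\cap D'}$ and $\mathrm{Alt}(W)$ is perfect.

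Let $\phi$ be good, with domain $D$. For $y\in D$ consider the six points $(\omega_i,y)$ for $i=1,2,3$ and $(\omega_i,\phi y)$ for $i=4,5,6$. Suitable conjugates of $c(\phi)$ generate $\mathrm{Alt}(6)$, acting simultaneously on all these sextuples. This has three consequences.

* The sets $D$ and $\phi(D)$ and the map $\phi^{-1}$ are good.
* If $D'\subset D$ is good, then $\phi|_{D'}$ is good. To see this, take the conjugates of $(\omega_1\,\omega_2\,\omega_3)_{D'}$ under this $\mathrm{Alt}(6)$.
* If $\psi$ is good with domain $\phi(D)$, then $\psi\phi$ is good. To see this, add the seventh point $(\omega_7,\psi\phi y)$ and use $c(\psi)$ to obtain $\mathrm{Alt}(7)$.

Disjoint unions of good maps are clearly good. Starting from $\Phi$, these operations give every definable subset and every admissible partial bijection of $\Sigma$.

Now take an admissible 3-cycle $D_1\to D_2\to D_3$. After splitting it, we may assume that each $D_i$ lies in one layer or in $B_*$. Parametrize $D_1$ admissibly by a set $D\subset\Sigma$. Choose two layers $\omega',\omega''\ne\omega_*$ that miss all the $D_i$. Our 3-cycle lies in the copy of $\mathrm{Alt}(5)$ generated by the three admissible 3-cycles
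$$\{\omega'\}\times D\to\{\omega''\}\times D\to D_i.$$
If $D_i$ lies in a layer, this 3-cycle has the form $c(\phi)$. So $\Gamma'$ contains all admissible 3-cycles supported in $W\times\Sigma$. If $D_i\subset B_*$, the support of this 3-cycle avoids the layer $\omega_*$. Its conjugate by $\gamma$ is then supported in $W\times\Sigma$, so it too lies in $\Gamma'$. ∎

The group generated by the four $K_\alpha$ satisfies these hypotheses: for $\gamma$ take a 3-cycle with trivial labels through $B_*$ and two layers. Hence **the four $K_\alpha$ generate $G$**.

## 5. Property (T)

**Proposition 5.1.** *If $m$ is sufficiently large, then $G$ has property (T).*

*Proof.* Let $H$ be one of the groups $H_\alpha$ or $H_{\alpha\beta}$. It acts freely on $U$, so it has a definable fundamental domain in $B$. Call a nonempty definable subset $D$ of this domain *uniform* if
$$\Omega_D=\{(h,j)\in H\times J:(hx,j)\in X\}$$
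does not depend on $x\in D$. The part of $X$ over $HD$ is then $D\times\Omega_D$, and $\mathrm{Alt}(\Omega_D)$ acts on it. The fundamental domain has finite partitions into uniform sets, and any two have a common refinement.

**Step 1: $\varepsilon(K_\alpha,K_\beta)\le1/5$ for $\alpha\ne\beta$.** Take $H=H_{\alpha\beta}$. Its partitions into cosets $H_\alpha h$ and $H_\beta h$ have maximal correlation at most $\varepsilon(H_\alpha,H_\beta)\le1/10$. The fibres of $\Omega_D\to H$ have size $mk$ or $mk+1$, for a single value of $k$. Since $H$ does not depend on $m$, Lemma 2.3 applies once $m$ is large. It gives $\varepsilon(A_\alpha(D),A_\beta(D))\le1/5$, where $A_\alpha(D)\le\mathrm{Alt}(\Omega_D)$ is the product of the alternating groups over the cosets of $H_\alpha$.

For a finite partition $\mathcal D$ of the fundamental domain into uniform sets, put $K_\alpha^{\mathcal D}=\prod_{D\in\mathcal D}A_\alpha(D)$. The irreducible representations of $\prod_D\mathrm{Alt}(\Omega_D)$ are tensor products, and so are the projections onto the two fixed spaces. Hence $\varepsilon(K_\alpha^{\mathcal D},K_\beta^{\mathcal D})\le1/5$.

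Each $K_\alpha^{\mathcal D}$ lies in $K_\alpha$, and each generator of $K_\alpha$ lies in $K_\alpha^{\mathcal D}$ once $\mathcal D$ is fine enough. So $K_\alpha$, $K_\beta$ and $\langle K_\alpha,K_\beta\rangle$ are the directed unions of the corresponding finite groups. The projections onto fixed vectors converge strongly, and the bound passes to the limit.

Now let $\mathfrak b$ be the cocycle of an affine isometric action of $G$ on a real Hilbert space. Call a subset of $G$ *bounded* if $\mathfrak b$ is bounded on it. Finite sets are bounded, and so are inverses and products of bounded sets. By the Delorme–Guichardet theorem, it suffices to prove that $G$ is bounded.

**Step 2: each $K_\alpha$ is bounded.** Identify $\mathbb F_p^3$ with a subset of $W$, and regard its coordinates $q_0,q_1,q_2$ as three more registers. We let seven finite groups act on $\mathbb F_p^3\times B\times\{1\}\subset X$, fixing the rest of $X$. Four are the $H_\alpha$, acting through $B$. The other three, one for each $i$ modulo 3, are generated by the maps
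$$q_i\mathrel{+}=f\,q_{i+1}\qquad(f\in F).$$
Each generator is a finite product of admissible permutations of order $p$ that cycle $p$ disjoint definable sets. As $p$ is odd, the seven groups lie in $G$.

By Lemma 3.3, and because $U$ has class at most 5, any two of them generate a finite $p$-group of class at most 5. Since $1/10<1/6$, Lemmas 2.1 and 2.2 show that the group $\Lambda^+$ generated by all seven has property (T). So $\Lambda^+$ is bounded.

Consider the functions $f$ on $Y$ for which $\Lambda^+$ contains all six maps $q_i\mathrel{+}=fq_j$. They include $F$, because $1\in F$ gives $\mathrm{SL}_3(\mathbb F_p)\le\Lambda^+$. They are closed under sums, under products (take commutators), and under $\Lambda$-translation (conjugate). So they include all of $\mathcal A$.

Let $\sigma\in\mathrm{Alt}(W)$ be the map $q_0\mathrel{+}=q_1$. We have shown that the elements $\sigma_{U\times D\times\{1\}}$ with $1_D\in\mathcal A$ form a bounded set. Choose $\sigma'\in\mathrm{Alt}(W)$ with $\kappa=[\sigma,\sigma']\ne1$. Take commutators with the finitely many elements $\sigma'_{\{u\}\times Y\times\{1\}}$ and multiply over $u\in U$. We find that
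$$\{\kappa_{D\times\{1\}}:D\subset B\text{ definable}\}\quad\text{is bounded.}\tag{5.1}$$

Take $H=H_\alpha$, and fix a finite partition $\mathcal D$ of its fundamental domain into uniform sets. For $D\in\mathcal D$, $g\in\mathrm{Alt}(\Omega_D)$ and definable $D'\subset D$, let $g^{D'}$ act by $g$ on $D'\times\Omega_D$ and trivially elsewhere. The elements $g$ for which $\{g^{D'}:D'\subset D\}$ is bounded form a normal subgroup of $\mathrm{Alt}(\Omega_D)$. It is nontrivial by (5.1), so it is the whole group. Every element of $K_\alpha$ is a product of elements $g^{D'}$, one for each of the finitely many pairs $(D,g)$. So $K_\alpha$ is bounded.

**Step 3: $G$ is bounded.** By Schoenberg's theorem, for each $s>0$ there are a unitary representation of $G$ and a unit vector $\xi_s$ with
$$\langle g\xi_s,\xi_s\rangle=e^{-s\|\mathfrak b(g)\|^2}.$$
By Step 2, $\|(1-P_{K_\alpha})\xi_s\|\to0$ as $s\to0$. Since $1/5<1/3$, Step 1 and Lemma 2.1 give $\|(1-P_G)\xi_s\|\to0$. So for some $s>0$ we have $e^{-s\|\mathfrak b(g)\|^2}\ge1/2$ for all $g\in G$. ∎

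## 6. Two generators: proof of Theorem A

We compose permutations from right to left. Multiplying a permutation by a transposition of two points in different cycles merges those cycles.

Choose $s$ not divisible by 3 and put $m=15s+3$. Take $s$ so large that Proposition 5.1 holds and $s\ge4|\Phi|+3$. This is possible because $|\Phi|=O(\log m)$.

### Two permutations of $W$

We define $\bar a$ of order 2 and $\bar b$ of order 3 from three kinds of pieces.

* *One marker*, on $\{0,\dots,5\}$, with $\bar b=(0\,1\,2)(3\,4\,5)$ and $\bar a=(2\,3)(5\,1)$. Here $\bar b\bar a=(0\,1\,3)(2\,4\,5)$.
* *$s$ rings*, each on $\{0,\dots,11\}$, with $\bar b=(0\,1\,2)(3\,4\,5)(6\,7\,8)(9\ 10\ 11)$ and $\bar a=(2\,3)(5\,6)(8\,9)(11\ 1)$. Here $\bar b\bar a=(0\,1\,9\,6\,3)(2\ 4\ 5\ 7\ 8\ 10\ 11)$. We call the point 4 of a ring its *port*.
* *One spine*, made of $s-1$ three-cycles of $\bar b$, joined in a chain by $s-2$ disjoint transpositions of $\bar a$. Here $\bar b\bar a$ is a single cycle, and $\bar a$ has $s+1$ fixed points.

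Add to $\bar a$ the $s+1$ transpositions that match the fixed points in the spine with the points 0 of the marker and the rings. We obtain a transitive action on a set $W$ of size $15s+3$. The cycles of $\bar b\bar a$ are one cycle of length $8s$, the 3-cycle $(2\,4\,5)$ of the marker, and $s$ cycles of length 7. Each 7-cycle contains exactly one port, and $\bar a$ fixes the ports.

### Two permutations of $X$

Let $\bar a,\bar b$ permute the layers of $X$ and fix $B_*$. Let $\tau$ be the product of the following involutions, using each port at most once.

1. For each $\phi\in\Phi$, take two pairs of ports. For each of these pairs $(\omega,\omega')$, swap $(\omega,y)$ with $(\omega',\phi y)$ for all $y\in\operatorname{dom}\phi$.
2. On one more pair of ports, do the same for the identity map of the definable set $\{u_0\}\times\{e=1,\ w_0[0]=1\}\times\{1\}$.
3. For one more port $\omega_*$, swap each $x\in B_*$ with $(\omega_*,(x,1))$.

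Put
$$a=\bar a\tau,\qquad b=\bar b,\qquad\Gamma=\langle a,b\rangle.$$
The permutations $a,b$ are admissible. Since $\bar a$ and $\tau$ have disjoint supports, $a^2=b^3=1$.

**$\Gamma$ contains $\mathrm{Alt}(W)$.** Each transposition of $\tau$ joins two different cycles of $\bar b\bar a$ on $X$, of lengths 7 and 7 or of lengths 7 and 1. No cycle meets two of these transpositions. So the cycles of $ba$ have lengths in $\{3,7,8,14,8s\}$, and the 3-cycles are exactly those coming from the marker. As $3\nmid56s$, we get $(ba)^{56s}=(2\,4\,5)^{\pm1}\in\mathrm{Alt}(W)$.

Let $S\subset W$ be maximal subject to containing these three points and satisfying $\mathrm{Alt}(S)\le\Gamma$. If $|S'|\ge3$, $S'\cap S\neq\emptyset$ and $\mathrm{Alt}(S')\le\Gamma$, then $S'\subset S$ by maximality. Since $\bar b(4)=5$, this gives $\bar bS=S$.

Let $S_0$ be $S$ with the ports removed. Then $a\,\mathrm{Alt}(S_0)\,a=\mathrm{Alt}(\bar aS_0)$, and $\bar aS_0$ contains the point 4 of the marker. So $\bar aS_0\subset S$. As $\bar a$ fixes the ports, $S$ is also $\bar a$-invariant. By transitivity, $S=W$.

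**$\Gamma$ contains $G$.** Let $(\omega,\omega')$ be a pair of ports used for $\phi\in\Phi$, and let $\omega_1,\dots,\omega_4$ be distinct non-ports. Since $\tau=a\bar a$ and $\bar a$ normalizes $\mathrm{Alt}(W)$, the group $\Gamma$ contains $\theta=\tau(\omega_1\,\omega_2\,\omega)\tau$. For $y\in\operatorname{dom}\phi$, consider the five points
$$(\omega_1,y),\quad(\omega_2,y),\quad(\omega',\phi y),\quad(\omega_3,\phi y),\quad(\omega_4,\phi y).$$
The permutation $\theta$ cycles the first three, and $(\omega'\,\omega_3\,\omega_4)$ cycles the last three. Outside these quintuples the two permutations have disjoint supports. So their commutator acts on each quintuple as the same 3-cycle, through the middle point and one point from each side, and is trivial elsewhere. This is $c(\phi^{-1})$ for a suitable choice of layers. Lemma 4.2 with $\gamma=a$ gives $\Gamma\ge G$.

**Conclusion.** The subgroup $G$ is normal in $\Gamma$ and contains $b$, so it has index at most 2. By Proposition 5.1, $\Gamma$ has property (T).

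On $X_\nu$ the group $\Gamma$ induces $\mathrm{Alt}(n)$ or $\mathrm{Sym}(n)$, according to the sign of $a$. Compare $X_{(n,0)}$ with $X_{(n,1)}$. The permutation $\bar a$ and the involution (3) have equally many transpositions on both. The involutions (1) come in pairs and contribute an even number. The involution (2) has no transpositions on the first set and $p^{4\ell-1}$ on the second. So the two signs differ, and $\Gamma$ maps onto both $\mathrm{Alt}(n)$ and $\mathrm{Sym}(n)$ for all large $n$.

Finally, Miller [Mi] proved that for every $n\ge9$ both groups are generated by an element of order 2 and an element of order 3. Append such generators to $a$ and $b$, as extra coordinates, for the finitely many missing groups. The new group maps onto $\Gamma$ with finite kernel, so it has property (T). This proves Theorem A. Corollary B follows, because the finite quotients of a Kazhdan group are expanders with respect to the images of a fixed finite generating set. ∎

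## 7. Direct powers: proof of Theorem C

The notation here is independent of §§3–6, and all implied constants are absolute. The idea is that one permutation can store about $n\log n$ field elements, and short words can read them out. We use this to store expanding generators of a power of $\mathrm{SL}_3(\mathbb F_5)$. Such generators exist by [SGL]; we prove the form we need directly.

Let $S=\mathrm{Alt}(n)$, and let $I$ be a set of size $t$. Define $k\ge1$ by $5^{k+3}\le n<5^{k+4}$. Let $A=\mathbb F_5^k$, let $A_0\le A$ be a hyperplane, and embed $\mathbb F_5^3\times A$ in $\{1,\dots,n\}$. For $f:I\times A\to\mathbb F_5$ and distinct $u,v\in\mathbb Z/3$, let $e_{uv}(f)\in S^I$ act, in coordinate $i$, on $\mathbb F_5^3\times\{x\}$ by $q_u\mathrel{+}=f(i,x)q_v$.

**The generators.** Embed $I$ in $\mathbb F_5^D$, where $D=(k+4)nd$. Let $M$ be the space of restrictions to $I$ of affine functions. Put $R=10\cdot5^6d$, so that $N:=R|A_0|k\ge10(D+1)$. Choose $N$ elements
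$$m_{r,x,j}\in M\qquad(1\le r\le R,\ x\in A_0,\ 1\le j\le k)$$
so that every linear hyperplane of $M$ misses at least half of them. By Hoeffding's inequality, a random choice fails with probability at most $5^{D+1}e^{-0.18N}<1$.

Every function $\varphi:A_0\to A$ has the form $(\alpha-\beta)|_{A_0}$ for even permutations $\alpha,\beta$ of $A$. Indeed, choose the values $\beta(x)$ and $\alpha(x)=\beta(x)+\varphi(x)$ one at a time. Injectivity excludes fewer than $2|A_0|<|A|$ choices at each step. Then extend both maps to even permutations.

Apply this to $\varphi(x)=(m_{r,x,j}(i))_{j\le k}$ for each $r$ and $i$. Letting the resulting permutations $\alpha_{r,i},\beta_{r,i}$ act on the second factor of $\mathbb F_5^3\times A$, we obtain elements $\alpha_r,\beta_r\in S^I$.

Let $a,b$ be the generators of Corollary B, embedded diagonally in $S^I$. Our multiset consists of all the $\alpha_r^{\pm1}$ and $\beta_r^{\pm1}$, together with $R$ copies of $a^{\pm1}$ and $b^{\pm1}$. It has size $8R$.

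Let $\xi$ be a unit vector in a nontrivial irreducible representation $V$ of $S^I$. Write $|g|=\|g\xi-\xi\|$ and
$$\mathcal E=|a|^2+|b|^2+\frac1R\sum_r\big(|\alpha_r|^2+|\beta_r|^2\big).$$
The gap is the infimum of $\mathcal E/8$, so we must bound $\mathcal E$ from below. By Corollary B, $|\sigma|=O(|a|+|b|)$ for every diagonal element $\sigma$.

**Reading the stored data.** For $u\in\mathbb Z/3$, $r\le R$, $j\le k$ and $z\in A_0$, consider the abelian group
$$K_{u,r,j,z}=\big\{e_{u,u+1}\big(g(x)\,m_{r,x+z,j}(i)\big)\ :\ g:A\to\mathbb F_5\text{ supported on }A_0\big\}.$$
Each of its elements is a product of $O(1)$ diagonal elements and $O(1)$ elements $\alpha_r^{\pm1},\beta_r^{\pm1}$. To see this, conjugate the diagonal element $e_{u,u+2}(x_j)$ by $\alpha_r$ and by $\beta_r$, and divide. This gives $e_{u,u+2}(\alpha_{r,i}(x)_j-\beta_{r,i}(x)_j)$. A commutator with the diagonal element $e_{u+2,u+1}(g)$ gives the case $z=0$. Conjugating by a diagonal translation gives the general case. Averaging over the indices, we get
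$$\operatorname{avg}\operatorname{dist}(\xi,V^{K_{u,r,j,z}})^2=O(\mathcal E).\tag{7.1}$$

**A large subgroup almost fixes $\xi$.** Let $L=\prod_{x\in A_0}L_x\le S^I$, where $L_x=\mathrm{SL}_3(\mathbb F_5)^I$ acts on $\mathbb F_5^3\times\{x\}$. We claim that
$$\operatorname{avg}\,(1-P_{K_{u,r,j,z}})\ge\tfrac16\big(1-2/\sqrt5\big)(1-P_L).\tag{7.2}$$
It suffices to check this in a nontrivial irreducible representation of $L$. There some $L_x$ has no invariant vectors.

The three groups $H_u=\{e_{u,u+1}(m\,1_x):m\in M\}$ generate $L_x$, because $M$ generates the algebra $\mathbb F_5^I$. Any two of them generate a 5-group of class 2. Lemmas 2.1 and 2.2 give $\sum_u(1-P_{H_u})\ge1-2/\sqrt5$.

The group $K_{u,r,j,z}$ contains $e_{u,u+1}(m_{r,x+z,j}1_x)$. As $r,j,z$ vary, any nontrivial character of $H_u\cong M$ is nontrivial on at least half of these elements. So for fixed $u$, the average of $1-P_{K_{u,r,j,z}}$ is at least $\frac12(1-P_{H_u})$. This proves (7.2).

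By (7.1) and (7.2), $\operatorname{dist}(\xi,V^L)^2=O(\mathcal E)$. Hence, for every diagonal $\sigma$,
$$\operatorname{dist}(\xi,V^{\sigma L\sigma^{-1}})^2=O(\mathcal E).\tag{7.3}$$

**Conclusion.** We have $L=L_\circ^{\,I}$, where $L_\circ=\mathrm{SL}_3(\mathbb F_5)^{A_0}\le S$. Write $V=\bigotimes_iV_i$, and choose $i$ with $V_i$ nontrivial. The projection $P_{\sigma L\sigma^{-1}}$ is dominated by $P_{\sigma L_\circ\sigma^{-1}}$ acting on the factor $V_i$. By Schur's lemma, the average of the latter over $\sigma\in S$ is the scalar
$$1-\eta=\dim V_i^{L_\circ}/\dim V_i.$$
So (7.3) gives $\eta=O(\mathcal E)$. It remains to bound $\eta$ from below.

The group $L_\circ$ contains a product $h$ of $20\cdot5^{k-1}=\Omega(n)$ disjoint 5-cycles. Its conjugacy class $\mathcal C$ in $S$ satisfies $\log|\mathcal C|=\Omega(\log|S|)$. Liebeck and Shalev [LiS] proved that, in any nonabelian finite simple group, every element is a product of $O(\log|S|/\log|\mathcal C|)$ elements of a given nontrivial class $\mathcal C$. So every $g\in S$ is a product of $O(1)$ conjugates of $h$.

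In the normalized Hilbert–Schmidt norm on $V_i$ we have $\|h-1\|_2^2\le4\eta$. This norm is unitarily invariant, so $\|g-1\|_2^2=O(\eta)$ for all $g\in S$. The average of $\|g-1\|_2^2$ over $S$ equals 2. Therefore $\eta$, and with it $\mathcal E$, is bounded below by a positive absolute constant. ∎

## References

[BHV] B. Bekka, P. de la Harpe, A. Valette, *Kazhdan's Property (T)*, Cambridge University Press, 2008.

[BK] L. Bartholdi, M. Kassabov, Groups with property (T) and many alternating group quotients, *Groups Geom. Dyn.* 19 (2025), 647–660.

[CK] P.-E. Caprace, M. Kassabov, Tame automorphism groups of polynomial rings with property (T) and infinitely many alternating group quotients, arXiv:2210.00730.

[Co] M. Conder, Generators for alternating and symmetric groups, *J. London Math. Soc.* 22 (1980).

[DJ] J. Dymara, T. Januszkiewicz, Cohomology of buildings and their automorphism groups, *Invent. Math.* 150 (2002).

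[EJ] M. Ershov, A. Jaikin-Zapirain, Property (T) for noncommutative universal lattices, *Invent. Math.* 179 (2010).

[EJK] M. Ershov, A. Jaikin-Zapirain, M. Kassabov, Property (T) for groups graded by root systems, *Mem. Amer. Math. Soc.* 249 (2017); arXiv:1102.0031.

[Gi] R. Gilman, Finite quotients of the automorphism group of a free group, *Canad. J. Math.* 29 (1977), 541–551.

[Ka] M. Kassabov, Symmetric groups and expander graphs, *Invent. Math.* 170 (2007), 327–354; arXiv:math/0505624.

[KKN] M. Kaluba, D. Kielak, P. Nowak, On property (T) for $\mathrm{Aut}(F_n)$ and $\mathrm{SL}_n(\mathbb Z)$, *Ann. of Math.* 193 (2021).

[KNO] M. Kaluba, P. Nowak, N. Ozawa, $\mathrm{Aut}(F_5)$ has property (T), *Math. Ann.* 375 (2019).

[LiS] M. Liebeck, A. Shalev, Diameters of finite simple groups: sharp bounds and applications, *Ann. of Math.* 154 (2001).

[LS] A. Lubotzky, Y. Shomroni, Expansion in powers of simple groups of Lie type, arXiv:2611.21492.

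[Mi] G. A. Miller, On the groups generated by two operators, *Bull. Amer. Math. Soc.* 7 (1901).

[Ne] V. Nekrashevych, Simple groups of dynamical origin, *Ergodic Theory Dynam. Systems* 39 (2019).

[Ni] M. Nitsche, Computer proofs for property (T), and SDP duality, preprint, 2020.

[SGL] Salehi Golsefidy and Li, Minimal generating sets for expanding Cayley graphs, preprint, 2026 (as quoted in [LS]).
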